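\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sx}{\mathsf x}
\newcommand{\sk}{\mathsf k}
\newcommand{\sy}{\mathsf y}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Concentration and the local limit theorem]
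{On the concentration and the local limit theorem for random walks and jump-diffusions under polynomial volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compactly generated locally compact group of polynomial growth of degree $D$, every aperiodic random walk lies in a given compact set at time $n$ with probability $O(n^{-D/2})$, uniformly over two-sided translates of the set. If the walk is centered and has a finite second moment, then it satisfies the local limit theorem modulo the maximal compact normal subgroup. No density, symmetry or Diophantine condition is assumed. As an application we find the exact large time behaviour of invariant symmetric jump-diffusions with finite second moment on homogeneous spaces of polynomial growth, including those which have no heat kernel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}\label{s1}

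Let $G$ be a non-compact, second countable, compactly generated locally compact group, with identity $e$, word length $|\cdot|$ and Haar measure $m$. We suppose throughout that $G$ has polynomial volume growth. Then $G$ is unimodular, and its structure is given by the following theorem of V.\ Losert \cite{Lo}, which extends that of M.\ Gromov \cite{Gr}; see also \cite[Theorem 3.16]{TT}.

\medskip\noindent
\emph{The group $G$ has a maximal compact normal subgroup $W$, and $G/W$ is a closed cocompact subgroup of a semidirect product $M=N\rtimes K$, where $N$ is a simply connected nilpotent Lie group, $K$ is a compact Lie group, and the projection of $G/W$ to $K$ is dense.}
\medskip

We write $(\sx(g),\sk(g))\in N\rtimes K$ for the image of $g$, and identify $N$ with its Lie algebra $\fn$ by the exponential map. Let $N=N_1\supset\dots\supset N_{s+1}=\{e\}$ be the lower central series. Fix a $K$-invariant Euclidean structure on the Lie algebra of $M$, and let $V_j$ be the orthogonal complement of $N_{j+1}$ in $N_j$. For $x=\sum_jx_j$ with $x_j\in V_j$, put
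\[
\delta_rx=\sum_jr^jx_j,\qquad \|x\|=\max_j|x_j|^{1/j},\qquad D=\sum_jj\dim V_j .
\]
A ball of large radius $r$ in $G$ has volume comparable to $r^D$.

Let $\mu$ be a probability measure on $G$, let $\mu^n$ be its $n$-th convolution power, and let $S_n=g_1\cdots g_n$ be the random walk with step law $\mu$. Our standing hypothesis is \emph{aperiodicity}:
\begin{itemize}
\item[(A)] the support of $\mu$ is contained neither in a proper closed subgroup nor in a coset of a proper closed normal subgroup.
\end{itemize}
For exact asymptotics we add the following pair (M) of conditions:
\begin{itemize}
\item[(M-1)] $\int|g|^2\,\mu(dg)<\infty$;
\item[(M-2)] $\int\chi\,d\mu=0$ for every continuous homomorphism $\chi:G\to\R$.
\end{itemize}
For symmetric $\mu$, (M-2) follows from (M-1). A typical measure with (A) and (M) is the uniform measure on a finite symmetric set which contains $e$ and generates a dense subgroup. Unless $G$ is discrete, all its powers are singular with respect to $m$.

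\medskip

The principle that volume growth governs the long time behaviour of a Markov process is well established. J.\ Masamune, T.\ Uemura and J.\ Wang \cite{MUW}, whose paper is our starting point, gave volume tests for the conservativeness and the recurrence of symmetric jump-diffusions. Their tests use only upper bounds on the jump kernel, which may be arbitrarily singular. They show that a small volume prevents the process from spreading. The converse, that the process does spread over the available volume, is usually derived from a Nash inequality. This is the method of N.\ Th.\ Varopoulos, see \cite{VSC,HS}, and it gives the rate $n^{-D/2}$ for measures with a density. C.\ Cuny and T.\ Retzlaff \cite{CR} obtained this rate when some power of $\mu$ is not singular. For a finitely supported measure on a non-discrete group, however, the Nash inequality may fail.

Our first result is that the rate holds for every aperiodic measure.

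\begin{theorem}\label{t1}
Assume {\rm (A)}. For every compact set $U\subset G$ there is a constant $C$ such that
\[
\sup_{x,y\in G}\mu^n(xUy)\le Cn^{-D/2}\qquad\text{for all }n\ge1 .
\]
\end{theorem}

For $G=\R^D$ this is the classical bound on concentration functions, see \cite{Es}. We turn to the exact asymptotics, with $m$ normalized as in \eqref{haar} below.

\begin{theorem}\label{t2}
Assume {\rm (A)} and {\rm (M)}. There is a smooth, strictly positive probability density $p$ on $N$ such that, for every $W$-invariant function $f\in C_c(G)$,
\[
\lim_{n\to\infty}\ \sup_{z\in G}\bigg|\,n^{D/2}\int f(z^{-1}g)\,\mu^n(dg)-p\big(\delta_{1/\sqrt n}\,\sx(z)\big)\int f\,dm\,\bigg|=0 .
\]
In particular, if $W$ is trivial, then $n^{D/2}\mu^n$ converges vaguely to $p(0)\,m$.
\end{theorem}

The function $p$ is the heat kernel at time one of the operator \eqref{gen}. Neither (M-1) nor the $W$-invariance of $f$ can be dropped; see Section \ref{s6}.

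On $\R^D$, Theorem \ref{t2} is the theorem of C.\ Stone \cite{St}. G.\ Alexopoulos proved local limit theorems under polynomial growth for finitely supported measures on discrete groups \cite{A1} and for compactly supported densities on connected Lie groups \cite{A2}. For singular measures, two families of groups have been studied. The first consists of groups of Euclidean motions. After work of D.\ Kazhdan \cite{Ka} and Y.\ Guivarc'h \cite{G2} in the plane, P.\ Varj\'u \cite{Va} proved the local limit theorem for random isometries in every dimension, under a moment condition whose order in general grows with the dimension. The second consists of simply connected nilpotent Lie groups. After work of E.\ Breuillard \cite{B1}, P.\ Diaconis and R.\ Hough \cite{DH}, and Hough \cite{Ho}, the theorem was proved by T.\ B\'enard and Breuillard \cite{BB} under a moment of order $2(\dim G)^2$. They also treat non-centered walks, for which we only give the bound of Theorem \ref{t1}. To our knowledge Theorem \ref{t2} is the first local limit theorem for singular measures on general groups of polynomial growth, and the sufficiency of two moments is new already for general nilpotent Lie groups.

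\medskip

Finally we return to jump-diffusions. Let $(X,d,m)$ be a non-compact geodesic metric space with compact closed balls and a non-zero Radon measure. We assume:
\begin{itemize}
\item[(H-1)] a closed group $G$ of $m$-preserving isometries acts transitively on $X$;
\item[(H-2)] the volume $V(r)$ of a ball of radius $r$ grows at most polynomially;
\item[(H-3)] $(\cE,\cF)$ is a $G$-invariant, irreducible, conservative, regular symmetric Dirichlet form on $L^2(X;m)$, with jump measure $j(x,dy)\,m(dx)$ for a $G$-invariant kernel $j$.
\end{itemize}
Under the hypotheses of \cite[Theorem 1.1]{MUW}, conservativeness follows from (H-2). We shall see that $G$ is a group of the above type and that the semigroup $(T_t)$ has a Feller version. Let $(X_t)$ be the corresponding process.

\begin{theorem}\label{t3}
Under {\rm (H-1)--(H-3)} we have $V(r)\asymp r^D$ for $r\ge1$, and
\[
\sup_{x,y\in X}\mathbf P_x\big(d(X_t,y)\le1\big)\le\frac{C}{V(\sqrt t)}\qquad\text{for }t\ge1 .
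\]
If moreover $\int_{d(x,y)>1}d(x,y)^2\,j(x,dy)<\infty$, then there is $c>0$ such that
\[
\lim_{t\to\infty}t^{D/2}\,T_tf(x)=c\int f\,dm
\]
for all $x\in X$ and all $W$-invariant $f\in C_c(X)$.
\end{theorem}

For jump kernels with finite second moment, the recurrence test \cite[Theorem 1.2]{MUW} asks for quadratic volume growth. In the homogeneous setting Theorem \ref{t3} replaces this test by an exact asymptotic formula, valid for every $D$. For the qualitative relation between recurrence and growth of groups, see \cite{GR}.

\medskip

The proofs use no Fourier analysis. The walk acts on the right, so it preserves regularity under \emph{left} translations. We prove a Nash inequality and a compactness lemma for functions with this regularity. Both rest on an approximation property, established in Section \ref{s2}: elements of each layer of $N$ can be reached by words of the optimal length, up to an error which is either absent or extremely small in the directions where conjugation would magnify it. Sections \ref{s3}, \ref{s4} and \ref{s5} contain the proofs of the three theorems, and Section \ref{s6} contains examples.

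\section{Preliminaries: the Approximation Property}\label{s2}

Conditions (A) and (M) pass to $G/W$. In Sections \ref{s2}--\ref{s4} we may therefore suppose that $G$ is a closed cocompact subgroup of $M$. We use a word length $|\cdot|$ of $M$, which on $G$ is comparable to the original one, and put $B(r)=\{g\in G:|g|\le r\}$. Commutators are $[g,h]=ghg^{-1}h^{-1}$.

By Guivarc'h's description of balls in nilpotent groups \cite{G1}, see also \cite{B2},
\begin{equation}\label{box}
1+|g|\asymp1+\|\sx(g)\|,\qquad\text{and hence}\qquad\|\Ad g\|\le C(1+|g|)^C .
\end{equation}
The group law $y\circ_ry'=\delta_{1/r}(\delta_ry\cdot\delta_ry')$ on $\fn$ is polynomial in $(y,y',1/r)$. As $r\to\infty$ it tends to the law $\circ$ of the associated graded group $N_\infty$. With $\sy_r(g)=\delta_{1/r}\sx(g)$ we have
\begin{equation}\label{law}
\sy_r(gh)=\sy_r(g)\circ_r\sk(g)\sy_r(h).
\end{equation}
Thus $\sy_r(gh)-\sy_r(g)\to0$ uniformly for $|g|=O(r)$ and bounded $h$. By Weil's integration formula over the compact space $G\backslash M$, we can therefore normalize $m$ so that
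\begin{equation}\label{haar}
\lim_{r\to\infty}r^{-D}\int_G\Phi(\sy_r(g))\,m(dg)=\int_\fn\Phi(y)\,dy\qquad\text{for }\Phi\in C_c(\fn).
\end{equation}

Let $M^\circ=N\rtimes K^\circ$ be the identity component of $M$, with Lie algebra $\fm=\fn\oplus\fk$, and let $K'=[K^\circ,K^\circ]$. Let $\fl$ be the ideal of $\fm$ generated by $[\fk,\fm]$. It is the Lie algebra of the closed connected normal subgroup
\[
L=N_L\rtimes K'
\]
of $M$, where $N_L$ is the ideal of $\fn$ generated by $[\fk,\fn]$. Complete reducibility gives $[\fk,[\fk,\fm]]=[\fk,\fm]$, and so $[\fm,\fl]=\fl$. Since $M^\circ/L=(N/N_L)\times(K^\circ/K')$, the $j$-th term of the lower central series of $M^\circ$ lies in the closed group $N_jL$ for $j\ge2$. We split $V_j=V_j^0\oplus V_j'$, where $V_j^0$ is the space of $K^\circ$-fixed vectors and $V_j'=[\fk,V_j]\subset L$. Finally, define closed normal subgroups of $G$ by
\[
G_1=G\cap M^\circ,\qquad G_{j+1}=\overline{[G_1,G_j]} .
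\]

\begin{lemma}\label{struct}
If $G'$ is a closed subgroup of finite index in $G_1$, then $\Ad G'$ is Zariski dense in $\Ad M^\circ$. Moreover $L\subset G_j\subset N_jL$ for $j\ge2$; in particular $G_{s+1}=L$.
\end{lemma}

\begin{proof}
The group $\Ad M^\circ$ is real algebraic, being the semidirect product of the unipotent group $\Ad N$ and the compact group $\Ad K^\circ$. Let $Y$ be the Zariski closure of $\Ad G'$. Its projection to $\Ad K^\circ$ is closed and dense, hence onto. So $Y\cap\Ad N$ is cocompact in $Y$, and therefore in $\Ad N$. It is algebraic, hence connected, and so equals $\Ad N$. This proves the first assertion.

It follows that every $\Ad G_1$-invariant subspace of $\fm$ is an ideal. This applies to the Lie algebra $\fg$ of $G$. By Gromov's theorem $G_1/G^\circ$ has a nilpotent subgroup $G'/G^\circ$ of finite index. Then $G'$ acts on $\fm/\fg$ through a nilpotent group, and by density so does $M^\circ$. Hence $\fm/\fg$ is nilpotent, and $\fl=[\fm,\fl]$ forces $\fl\subset\fg$. Thus $L\subset G_1$.

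Suppose $L\subset G_j$. Differentiating $t\mapsto[g,\exp tZ]$, we see that the Lie algebra of $G_{j+1}$ contains $(\Ad g-1)\fl$ for $g\in G_1$, and by density for $g\in M^\circ$. So it contains $[\fm,\fl]=\fl$. The inclusion $G_j\subset N_jL$ was observed above.
\end{proof}

For the rest of this section, fix a probability measure $\kappa$ whose support generates a dense subgroup of $G$. A continuous function $\ell:G\to[0,\infty)$ is called an \emph{admissible length} if
\[
\ell(e)=0,\qquad\ell(g^{-1})=\ell(g),\qquad\ell(gh)\le\ell(g)+\ell(h),\qquad\int\ell^2\,d\kappa\le1 .
\]
All constants below are independent of $\ell$.

\begin{lemma}\label{open}
Let $O$ be a non-empty relatively open subset of $G$ or of some $G_j$. There is $C_O$ such that every admissible length is at most $C_O$ at some point of $O$.
\end{lemma}

\begin{proof}
In each of these groups, the points all of whose relative neighbourhoods have this property form a closed subgroup. In $G$ it contains $\supp\kappa$, by Chebyshev's inequality, and so equals $G$. This also settles the open subgroup $G_1$. If the lemma holds for $G_j$, then the corresponding subgroup of $G_{j+1}$ contains all $[g,h]$ with $g\in G_1$ and $h\in G_j$.
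\end{proof}

In general nothing can be said about the growth of $C_O$ as $O$ shrinks, as Liouville numbers show for $G=\R$. Inside $L$, however, the growth is slower than any power. The proof adapts the commutator scheme of Solovay and Kitaev \cite{DN}, whose version for compact semisimple groups is also used in \cite{Va}. Put $L(\tau)=\exp\{Z\in\fl:|Z|\le\tau\}$.

\begin{lemma}\label{SK}
Let $Q\subset L$ be compact and $\eta>0$. There is $C$ such that for every admissible $\ell$, $g\in Q$ and $\tau\in(0,1)$ there is $\gamma\in L$ with $g\gamma^{-1}\in L(\tau)$ and $\ell(\gamma)\le C\tau^{-\eta}$.
\end{lemma}

\begin{proof}
We may suppose $d_L=\dim\fl>0$ and $\eta<1/4$, and it suffices to obtain the exponent $6\eta$.

\emph{Step 1: contracting word maps.} Choose $A\in\fk$ such that $\exp\R A$ is dense in a maximal torus of $K^\circ$. Let the moduli of the non-zero eigenvalues of $\ad A$ on $\fm$ lie in $[4c_0,C_0]$, with $c_0>0$. For small $\ep$, the corresponding eigenvalues of $\Ad\exp\ep A$ are at distance between $3c_0\ep$ and $C_0\ep$ from $1$. Fix such an $\ep$ with
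\[
(3C_0\ep)^\eta\le c_0/(6C_0)<1/2,
\]
and choose $a\in G_1$ with $\|\Ad\sk(a)-\Ad\exp\ep A\|\le c_0\ep$.

The group $N$ acts trivially on the successive quotients of $\fm\supset N_1\supset N_2\supset\cdots$. So $\Ad a$ and $\Ad\sk(a)$ have the same eigenvalues on every quotient of $\fm$ by an ideal. In particular $T=\Ad a-1$ has spectral radius at most $2C_0\ep$. Let $E\subset\fm$ be the real spectral subspace of $T$ for the eigenvalues of modulus at least $c_0\ep$, and let $I$ be the ideal generated by $E$. Since $E=T^sE\subset\fl$, we have $I\subset\fl$. On $\fm/I$ the orthogonal map $\Ad\sk(a)$ is within $c_0\ep$ of the identity, so $\Ad\exp\ep A$ is within $2c_0\ep$ of it, and therefore $\ad A=0$ there. Thus a maximal torus, and with it all of $K^\circ$, acts trivially on $\fm/I$. Hence $I=\fl$. By Lemma \ref{struct} there are finitely many $g_i\in G_1$ with $\sum_i(\Ad g_i)E=\fl$.

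Consider the maps
\[
\Phi_i:L\to L,\qquad\Phi_i(w)=g_i\,[a,[a,\dots[a,w]\dots]]\,g_i^{-1},
\]
with $q$ commutators. Their differentials at $e$ are $T_i=(\Ad g_i)T^q|_\fl$. Put $\theta=(3C_0\ep)^q$. Then $2^q\le\theta^{-\eta}$ and $(c_0\ep/2)^q\ge\theta^{1+\eta}$. By the spectral radius formula for $T$ and $(T|_E)^{-1}$, we can fix $q$ so large that $\theta^\eta\le1/32$ and
\begin{equation}\label{contr}
\|T_i\|<\theta,\qquad\max_i|T_i^*\xi|>\theta^{1+\eta}\quad\text{for all unit vectors }\xi\in\fl .
\end{equation}
These inequalities persist when $a$ and the $g_i$ vary in small compact neighbourhoods. Given $\ell$, we use Lemma \ref{open} to choose them there with bounded $\ell$. Then, with constants independent of $\ell$,
\begin{equation}\label{word}
\ell(\Phi_i(w))\le2^q\ell(w)+C,\qquad\log\Phi_i(w)=T_i\log w+O(|\log w|^2),
\end{equation}
the second relation being for $w$ near $e$.

\emph{Step 2: generators at all scales.} For a small $\rho>0$ put
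\[
\alpha_n=\rho(2\theta)^n,\qquad\beta_n=\frac{\rho}{4d_L}\Big(\frac{\theta^{1+\eta}}2\Big)^n .
\]
We construct finite sets $\Sigma_n\subset L$ on which $\ell\le C\theta^{-\eta n}$, such that
\begin{equation}\label{hull}
\max_{w\in\Sigma_n}|\log w|\le\alpha_n,\qquad\max_{w\in\Sigma_n}|\langle\xi,\log w\rangle|\ge\beta_n\quad\text{for all unit }\xi\in\fl .
\end{equation}
Since $L=G_{s+1}$, Lemma \ref{open} provides $\Sigma_0$, with logarithms close to $\rho/2$ times an orthonormal basis. Let $\Sigma_{n+1}=\bigcup_i\Phi_i(\Sigma_n)$. We have $\alpha_n^2/\beta_{n+1}\le C\rho(8\theta^{1-\eta})^n\le C\rho$ with $C$ independent of $\rho$. So for small $\rho$ the quadratic error in \eqref{word} is at most $\beta_{n+1}\le\theta\alpha_n$, and \eqref{hull} follows by induction from \eqref{contr}.

\emph{Step 3: successive approximation.} Let $n\ge1$ and $g\in L(2d_L\alpha_{n-1})$. By \eqref{hull}, the convex hull of $\pm\log\Sigma_n$ contains the ball of radius $\beta_n$. Hence
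\[
\log g=\sum_{i=1}^{d_L}t_i\log w_i,\qquad w_i\in\Sigma_n,\qquad\sum_i(|t_i|+1)\le R_n:=C(4\theta^{-\eta})^n,
\]
with $C$ independent of $\rho$. Let $\gamma=\prod_iw_i^{\lfloor t_i\rfloor}$. Since $R_n^2\alpha_n\le C\rho(32\,\theta^{1-2\eta})^n\le C\rho$, the Campbell--Hausdorff formula gives, for small $\rho$,
\[
|\log(g\gamma^{-1})|\le d_L\alpha_n+C(R_n\alpha_n)^2\le2d_L\alpha_n .
\]
Fix such a $\rho$. Then $\ell(\gamma)\le CR_n\theta^{-\eta n}\le C\theta^{-3\eta n}$. By Lemma \ref{open} and compactness, any $g\in Q$ is brought into $L(\alpha_0)$ by an element of $L$ with bounded $\ell$. After $n$ further steps the error is at most $C\theta^{n/2}$ and the total length is at most $C\theta^{-3\eta n}$. This proves the lemma.
\end{proof}

We now reach the layers of $N$. Define normal subgroups $P_j$ of $M$ and $H_j$ of $G$ by
\[
P_0=M^\circ,\quad P_1=N_2N_L,\quad P_j=N_j\ \ (j\ge2),
\]
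\[
H_0=G_1,\quad H_1=G_2\cap N=G_2\cap P_1,\quad H_j=G_j\cap N_j\ \ (j\ge2).
\]
For $j\ge1$ let $\pi_j:N_j\to V_j$ be the projection. Let $\pi_0:M^\circ\to V_1^0$ send $g$ to the $V_1^0$-component of $\sx(g)$. Each $\pi_j$ is a homomorphism which vanishes on $P_{j+1}$, and $|\pi_j|$ is invariant under conjugation by $M$. Note that $\pi_1(P_1)=V_1'$.

It is convenient to work with sequences, two of which are identified if they agree for large $n$. Fix admissible lengths $\ell_n$ and numbers $r_n\to\infty$; we often omit the index $n$. A sequence is \emph{negligible} if, for every $E$, its terms lie in $L(r_n^{-E})$ for large $n$. It is \emph{cheap} if it is the product of a negligible sequence and a sequence $\gamma_n\in G$ with $|\gamma_n|+\ell_n(\gamma_n)=O(r_n)$. By \eqref{box}, sequences of size $O(r_n)$ normalize the negligible ones. So the cheap sequences form a group, and their terms lie in $G$.

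The following is the approximation property.

\begin{lemma}\label{layers}
Let $0\le j\le s$, and let $z_n\in P_j$ with $|z_n|=O(r_n)$. Then $z_n=b_nc_n$, where $(b_n)$ is bounded and $(c_n)$ is a cheap sequence in $H_j$. If $z_n\in H_j$, we can arrange that $b_n\to e$.
\end{lemma}

\begin{proof}
\emph{Step 1: bounded sequences.} Every bounded sequence in $L$ is cheap: apply Lemma \ref{SK} with $\tau=r_n^{-E}$ and $\eta=1/(2E)$, and let $E\to\infty$ slowly with $n$.

Let $(z_n)$ be bounded in $H_j$. By Lemma \ref{open} and compactness there are $\gamma_n$ with $z_n\gamma_n^{-1}\to e$ and $\ell_n(\gamma_n)\le r_n$, lying in $G_1$ if $j=0$ and in $G_{\max(j,2)}$ otherwise. For $j=0$ take $c=\gamma$. For $j\ge1$ we have $z\gamma^{-1}\in P_jL$, so $z\gamma^{-1}=bl$ with $b\in P_j$ and $l\in L$ both tending to $e$. Then $c=l\gamma=b^{-1}z$ is cheap and lies in $H_j$. Hence the last assertion of the lemma follows from the first.

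\emph{Step 2: the case $j=0$.} Let $U$ be a compact symmetric neighbourhood of $e$ in $M^\circ$, and let $Q\ni e$ be a relatively compact open set with $QG_1=M^\circ$. By compactness there are finitely many relatively compact open sets $O_i\subset G_1$ such that $UQ\subset\bigcup_iQ\gamma_i$ for every choice of $\gamma_i\in O_i$. Choose the $\gamma_i$ by Lemma \ref{open}. By induction, each element of $U^k$ lies in $Q\gamma$ for a product $\gamma$ of $k$ of them. This proves the case $j=0$.

\emph{Step 3: the spaces $V_j'$.} We claim that for $j\ge1$ every sequence of norm $O(r^j)$ in $V_j'$ is exactly $\pi_j(c)$ for a cheap sequence $c$ in $L\cap N_j$.

Let $v\in V_j$ have norm $O(r^j)$. By Step 2, applied to $v^{-1}$, there is a bounded sequence $b$ in $M^\circ$ such that $vb$ is cheap. Multiplying on the right by a sequence in $K'\subset L$, we make $\sk(b)$ central in $K^\circ$. Let $a$ be a bounded cheap sequence in $G_1$. Then $[a,b]\in N$, and so
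\[
[a,vb]=(ava^{-1})\,[a,b]\,v^{-1}\equiv\big((\sk(a)-1)v\big)\cdot[a,b]\pmod{N_{j+1}} .
\]
Taking the commutator with $a$ a total of $s$ times, we obtain a cheap sequence in $L$ congruent to $((\sk(a)-1)^sv)\cdot b'$. Here $b'=[a,\dots[a,b]\dots]$ is bounded and lies in $L$, so it is cheap and can be removed. Thus $(\sk(a)-1)^sv$ has the required form.

Since $K^\circ$ acts orthogonally, there are finitely many $k_i\in K^\circ$ for which $(v_i)\mapsto\sum_i(k_i-1)^sv_i$ maps onto $V_j'$. For all nearby $k_i$ the same holds, with a uniformly bounded right inverse. As $\sk(G_1)$ is dense in $K^\circ$, Lemma \ref{open} gives bounded cheap sequences $a_i$ with $\sk(a_i)$ this close to $k_i$. The claim follows.

\emph{Step 4: the spaces $V_j^0$.} Call a finite family of bounded sequences in $V_j^0$ a \emph{frame} if, uniformly in $n$, every vector $v\in V_j^0$ is a linear combination of its members with coefficients $O(|v|)$. We claim that $V_j^0$ has a frame with the following property. For each member $u$ and each integer sequence $q=O(r^j)$ there is a cheap sequence $c$ in $G_j$ with
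\[
\sx(c)\in N_j,\qquad\pi_j(\sx(c))=qu,
\]
where $\sk(c)$ is central in $K^\circ$ if $j=1$, and $\sk(c)=e$ if $j\ge2$.

Let $j=1$. By cocompactness $\pi_0(G_1)$ spans $V_1^0$. So Lemma \ref{open} gives bounded sequences $a_i$ in $G_1$, with $\ell(a_i)$ bounded, such that the $\pi_0(a_i)$ form a frame. The power $a_i^q$ is cheap. We multiply it on the right by an element of $K'$ to make its $K$-component central, and on the left by an element from Step 3 to cancel its $V_1'$-component.

Let $j\ge2$. The graded bracket $V_1\otimes V_{j-1}\to V_j$ is onto and $K$-equivariant. Hence $V_j^0$ has a frame consisting of vectors of two kinds:
\begin{itemize}
\item[(a)] the $V_j^0$-components of $[u,u']$, where $u,u'$ run over bases of $V_1'$ and $V_{j-1}'$;
\item[(b)] the brackets $[u,u']$, where $u,u'$ run over the frames of $V_1^0$ and $V_{j-1}^0$.
\end{itemize}
An integer of size $O(r^j)$ is a sum of two products $qq'$ with $q=O(r)$ and $q'=O(r^{j-1})$, so it suffices to treat one such product. Let $c$ and $c'$ be the cheap sequences corresponding to $qu$ and $q'u'$, given by Step 3 in case (a) and by induction in case (b). Then $[c,c']$ is cheap and lies in $G_j$. Moreover
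\[
[c,c']\equiv[\sx(c),\sx(c')]\pmod{V_j'N_{j+1}} .
\]
In case (a) this is trivial. In case (b), $\sx(c')$ commutes with $K^\circ$ modulo $V_j'N_{j+1}$, which suffices if $j\ge3$. If $j=2$, the same is true of $\sx(c)$, and $\sk(c)$ commutes with $\sk(c')$. So $[c,c']\in N_j$, and its $V_j^0$-component is that of $qq'[u,u']$. We cancel its $V_j'$-component by Step 3. This proves the claim.

\emph{Step 5.} Let $j\ge1$ and $z\in P_j$ with $|z|=O(r)$, so that $\pi_j(z)=O(r^j)$. By Step 3, and also Step 4 if $j\ge2$, there is a cheap $c$ in $H_j$ such that $b=\pi_j(zc^{-1})$ is bounded. Then $b^{-1}zc^{-1}$ lies in $P_{j+1}$ and has size $O(r)$. Since $H_{j+1}\subset H_j$ and $P_{s+1}=\{e\}$, descending induction on $j$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{t1}: the Concentration Estimate}\label{s3}

Let $\check\mu$ be the image of $\mu$ under inversion. From now on we take
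\[
\kappa=\sum_{k\ge1}2^{-k}\,\mu^k*\check\mu^k .
\]

\begin{lemma}
Under {\rm (A)}, the support of $\kappa$ generates a dense subgroup of $G$.
\end{lemma}

\begin{proof}
Let $H$ be the closed subgroup it generates, and let $a\in\supp\mu$. Then $aHa^{-1}\subset H$ and $\supp\mu\subset Ha$. If $aHa^{-1}=H$, then (A) shows first that $H$ is normal and then that $H=G$.

Suppose there is $h\in H\setminus aHa^{-1}$. By dimension, $a$ normalizes the identity component $H^\circ$, which is therefore normal in $G$. The $2^n$ elements
\[
h^{\ep_0}(ah^{\ep_1}a^{-1})\cdots(a^{n-1}h^{\ep_{n-1}}a^{1-n}),\qquad\ep_i\in\{0,1\},
\]
of $H$ have word length $O(n)$. They are distinct modulo $H^\circ$: otherwise, cancelling a common initial segment would give $a^iha^{-i}\in a^{i+1}Ha^{-i-1}$ for some $i$. This is impossible, because $H/H^\circ$ is a discrete subgroup of $G/H^\circ$, which has polynomial growth.
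\end{proof}

So Section \ref{s2} applies to $\kappa$. The next lemma is the main step.

\begin{lemma}\label{spread}
Let $U\subset G$ be compact. There is $C$ such that, for every admissible $\ell$ and every $r>0$, some probability measure $\nu$ supported in $\{\ell\le Cr\}$ satisfies
\[
\sup_{x,y\in G}\nu(xUy)\le Cr^{-D}.
\]
\end{lemma}

\begin{proof}
For bounded $r$ take the point mass at $e$. So let $r$ be large. We use repeatedly that $g,g'\in xUy$ implies $x^{-1}gg'^{-1}x\in UU^{-1}$. Let $U'$ be a compact neighbourhood of $UU^{-1}$ in $M$, and put $\Lambda(x)=\|\Ad(x^{-1})|_\fl\|$.

Lemma \ref{layers} has the following uniform form. For every $E$ there is $C$ such that, whenever $\ell$ is admissible, $r\ge C$, $z\in P_j$ and $|z|\le r$, there are $c\in H_j$ and $\gamma\in cL(r^{-E})$ with $|zc^{-1}|\le C$ and $\ell(\gamma)\le Cr$. Indeed, counterexamples with $C=n$ would form a sequence contradicting that lemma.

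Apply this to the points $z$, $|z|\le r$, of a lattice with large fixed spacing in the vector space $\pi_j(P_j)\subset P_j$. We get finite sets $\Sigma_j\subset H_j\cap B(2r)$, and an element $\gamma_j(c)$ for each $c\in\Sigma_j$, such that
\[
|\pi_j(c)-\pi_j(c')|>\sup_{U'\cap P_j}|\pi_j|\quad\text{for distinct }c,c'\in\Sigma_j,\qquad\prod_{j=0}^s\#\Sigma_j\ge r^D/C .
\]
Let $\xi=\gamma_s(c_s)\cdots\gamma_0(c_0)$, where the $c_j$ are independent and uniform in $\Sigma_j$.

Take two different tuples, with products $c=c_s\cdots c_0$ and $c'=c_s'\cdots c_0'$, and let $j$ be the least index at which they differ. Then $cc'^{-1}\in P_j$ and $\pi_j(cc'^{-1})=\pi_j(c_j)-\pi_j(c_j')$. Hence no conjugate of $cc'^{-1}$ lies in $U'$. By \eqref{box}, the corresponding values of $\xi$ satisfy $\xi\xi'^{-1}\in cc'^{-1}L(r^{E_0-E})$, where $E_0$ depends only on $M$. Take $E=E_0+D+3$. If $\Lambda(x)\le2r^{D+2}$, then conjugation by $x^{-1}$ maps the error into $L(2/r)$, and so $x^{-1}\xi\xi'^{-1}x\notin UU^{-1}$. Therefore
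\begin{equation}\label{near}
\mathbf P(\xi\in xUy)\le Cr^{-D}\qquad\text{if }\Lambda(x)\le2r^{D+2}.
\end{equation}

If $\fl=0$ we are done. Otherwise we treat large $\Lambda(x)$ by a small random perturbation. Let $Z_1,\dots,Z_{d_L}$ be an orthonormal basis of $\fl$, and let $J=r^{-D-1}\Z\cap[0,1/r]$. For $t\in J$, Lemma \ref{SK} gives $\zeta_i(t)\in L(r^{-D-2})\exp(tZ_i)$ with $\ell(\zeta_i(t))\le Cr$. Let $\zeta=\zeta_1(t_1)\cdots\zeta_{d_L}(t_{d_L})$, where the $t_i$ are uniform in $J$ and independent of each other and of $\xi$. Let $\nu$ be the law of $\zeta\xi$.

If $\Lambda(x)\le r^{D+2}$, we condition on $\zeta$ and apply \eqref{near} to $\zeta^{-1}x$. If $\Lambda(x)>r^{D+2}$, choose $i$ with $|\Ad(x^{-1})Z_i|\ge\Lambda(x)/d_L$, and condition on all variables except $t_i$. Suppose that two values $t\ne t'$ of $t_i$ give points of $xUy$. Then
\[
\exp Y\in UU^{-1},\qquad\text{where }\ Y=(t-t')\Ad(x^{-1})\big(Z_i+O(1/r)\big),
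\]
the error term being in $\fl$. So $|Y|\ge r/(2d_L)$, while the $\fk$-component $A$ of $Y$ is $O(1/r)$. This is impossible for large $r$. Indeed, the $V_j$-component of $\sx(\exp Y)$ equals $\int_0^1e^{u\ad A}Y_j\,du$ plus a continuous function of $(A,Y_1,\dots,Y_{j-1})$. As $A$ is small and $\exp Y$ is bounded, the components $Y_j\in V_j$ are bounded, one after another. Hence at most one value of $t_i$ is possible, and $\nu(xUy)\le1/\#J\le r^{-D}$.
\end{proof}

We can now run Nash's argument in the pseudo-Poincar\'e form used in \cite{HS}. Write $\rho(h)f(g)=f(gh)$ and $f*\sigma=\int\rho(h^{-1})f\,\sigma(dh)$, and let
\[
\cE_\sigma[f]=\frac12\int\|\rho(h)f-f\|_2^2\,\sigma(dh).
\]
For a probability measure $\sigma$ we have $\|f\|_2^2-\|f*\sigma\|_2^2=\cE_{\sigma*\check\sigma}[f]$.

\begin{proof}[Proof of Theorem \ref{t1}]
Let $\psi\in C_c(G)$ be non-negative and non-zero, and let $x\in G$. Put
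\begin{equation}\label{fn}
f_n(g)=\int\psi(gh^{-1}x)\,\mu^n(dh),\qquad a_n=\|f_n\|_2^2 .
\end{equation}
The constants below do not depend on $x$. Since $f_{n+k}=f_n*\mu^k$, the sequence $a_n$ decreases, and
\begin{equation}\label{diss}
\sum_{i\ge n}\cE_\kappa[f_i]=\sum_{k\ge1}2^{-k}\sum_{i\ge n}(a_i-a_{i+k})\le\sum_{k\ge1}k2^{-k}a_n=2a_n .
\end{equation}
As $G$ is not compact, $\cE_\kappa[f_n]>0$, and $\ell(h)=\|\rho(h)f_n-f_n\|_2/(2\cE_\kappa[f_n])^{1/2}$ is an admissible length. Let $\nu$ be given by Lemma \ref{spread} with $U=(\supp\psi)^{-1}$. Then $\|f_n*\nu\|_\infty\le Cr^{-D}$ and $\|f_n*\nu\|_1=\|\psi\|_1$. Hence
\[
\|f_n\|_2\le\|f_n-f_n*\nu\|_2+\|f_n*\nu\|_2\le Cr\,\cE_\kappa[f_n]^{1/2}+Cr^{-D/2}.
\]
Optimizing in $r$ gives $a_n^{1+2/D}\le C\cE_\kappa[f_n]$. With \eqref{diss} this yields $na_{2n}^{1+2/D}\le Ca_n$. So $b_n=n^{D/2}a_n$ satisfies $b_{2n}^{1+2/D}\le Cb_n$, and is bounded along the powers of $2$. By monotonicity,
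\begin{equation}\label{L2}
a_n\le Cn^{-D/2}.
\end{equation}

The measure $\check\mu$ also satisfies (A). So, for non-negative $\psi'\in C_c(G)$, the same bound holds for $f_n'(g)=\int\psi'(ghy^{-1})\,\mu^n(dh)$, uniformly in $y$. A change of variables gives
\begin{equation}\label{pair}
\langle f_i,f'_{n-i}\rangle=\int\varphi(x^{-1}gy^{-1})\,\mu^n(dg),\qquad\varphi(g)=\int\psi(u)\psi'(ug)\,m(du).
\end{equation}
Choose $\psi,\psi'$ so that $\varphi\ge1$ on the given compact set, take $i=\lfloor n/2\rfloor$, and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem \ref{t2}: the Local Limit Theorem}\label{s4}

We need a central limit theorem and a regularity lemma. Central limit theorems on such groups are classical, see \cite{Ra,A2}. We include a proof, by the usual method of correctors, in order to have one under (M) alone.

For a finite-dimensional orthogonal representation of $K$ without fixed vectors, the operator $1-\int\sk(g)\,\mu(dg)$ is invertible. This follows from strict convexity of the norm, since $\sk(\supp\mu)$ generates a dense subgroup of $K$. By (M-2), the mean $\int\sx(g)_1\,\mu(dg)$ is orthogonal to the $K$-fixed vectors of $V_1$. Conjugation by $v\in V_1$ adds $v-\sk(g)v$ to $\sx(g)_1$. So after conjugating $G$ inside $M$ we may suppose that
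\begin{equation}\label{mean}
\int\sx(g)_1\,\mu(dg)=0 .
\end{equation}
By \eqref{law}, this changes $\sy_r(z)$ by $o(1)$ when $|z|=O(r)$. As $p$ will be continuous and vanish at infinity, the assertion of Theorem \ref{t2} is unaffected.

Regard vectors in $\fn$ as left-invariant vector fields on $N_\infty$. By (M-1) and \eqref{box} we can define
\begin{equation}\label{gen}
\cL_k=\int\Big(\frac12\big(k\,\sx(g)_1\big)^2+k\,\sx(g)_2\Big)\mu(dg),\qquad\cL=\int_K\cL_k\,dk .
\end{equation}
The second order part of $\cL$ is non-degenerate on $V_1$. Indeed, its kernel $V''$ is $K$-invariant, and $\{g\in M:\sx(g)_1\perp V''\}$ is a closed subgroup which contains $\supp\mu$, hence $G$. Cocompactness forces $V''=0$.

By H\"ormander's theorem and the strong maximum principle, the left-invariant diffusion on $N_\infty$ generated by $\cL$ and started at $0$ has a smooth positive density $p_t$. It is $K$-invariant, and $p_t(y)=t^{-D/2}p_1(\delta_{1/\sqrt t}\,y)$. We put $p=p_1$.

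\begin{lemma}\label{clt}
The law of $(\sy_{\sqrt n}(S_n),\sk(S_n))$ converges weakly to $p(y)\,dy\,dk$.
\end{lemma}

\begin{proof}
Put $r=\sqrt n$. By \eqref{law}, $(\sy_r(S_i),\sk(S_i))_{i\ge0}$ is a Markov chain; let $\Pi_n$ be its transition operator. Let $\Phi\in C_c^\infty(\fn)$. Uniformly in $y$ and $r\ge1$, Taylor's formula for $\Phi_y(w)=\Phi(y\circ_rw)$ gives
\[
\Phi_y(w)-\Phi_y(0)=\Phi_y'(0)(w_1+w_2)+\tfrac12\Phi_y''(0)(w_1,w_1)+O\big(\|w\|^2\wedge\|w\|^3\big).
\]
Take $w=k\,\sy_r(g)$ and integrate. By \eqref{mean}, (M-1) and dominated convergence, $n(\Pi_n-1)\Phi(y,k)\to\cL_k\Phi(y)$ uniformly.

We can write $(\cL_k-\cL)\Phi=\sum_ic_i(k)\Phi_i$, a finite sum in which $\Phi_i\in C_c^\infty(\fn)$ and the $c_i$ lie in a finite-dimensional right-invariant space of functions on $K$ with mean zero. By the invertibility noted above, there are $\tilde c_i$ in this space with $\tilde c_i(k)-\int\tilde c_i(k\,\sk(g))\,\mu(dg)=c_i(k)$. The functions $\Psi_n(y,k)=\Phi(y)+n^{-1}\sum_i\tilde c_i(k)\Phi_i(y)$ then satisfy
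\[
\Psi_n\to\Phi,\qquad n(\Pi_n-1)\Psi_n\to\cL\Phi\qquad\text{uniformly.}
\]
The coordinates of the limiting diffusion are combinations of iterated integrals of Brownian motion and time, so they have all moments. Its semigroup thus preserves the Schwartz space, which implies that $C_c^\infty(\fn)$ is a core for $\cL$. The Trotter--Kurtz theorem \cite[Theorem 1.6.5]{EK} now gives $\Pi_n^n\Phi\to e^{\cL}\Phi$. So the law of $\sy_r(S_n)$ tends to $p(y)\,dy$.

For fixed $i$, we have $\sy_r(S_n)-\sy_r(S_{n-i})\to0$ in probability. The image of $\mu$ in $K$ is aperiodic, so its $i$-th power tends to Haar measure as $i\to\infty$, by the Kawada--It\^o theorem \cite{KI}. This gives the joint convergence.
\end{proof}

The following lemma turns regularity on the left at scale one into regularity on the right at all scales below the diffusive one.

\begin{lemma}\label{reg}
Let $r=r_n\to\infty$, and let $F_n\ge0$ be uniformly bounded integrable functions on $G$ such that
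\begin{itemize}
\item[(i)] $\sup_n\sup_x|F_n(bx)-F_n(x)|\to0$ as $b\to e$;
\item[(ii)] $\lim_{A\to\infty}\limsup_nr^{-D}\int_{G\setminus B(Ar)}F_n\,dm=0$;
\item[(iii)] $\cE_\kappa[F_n]\le Cr^{D-2}$.
\end{itemize}
Then $\lambda_n(z_n):=r^{-D/2}\|\rho(z_n)F_n-F_n\|_2\to0$ for every sequence $z_n\in G$ with $|z_n|=o(r)$.
\end{lemma}

\begin{proof}
Call a sequence of size $o(r)$ \emph{good} if $\lambda_n(z_n)\to0$. Good sequences form a group. By (ii), it is enough to check goodness with the $L^2$-norm taken over $B(Ar)$, for each fixed $A$.

By (iii), $\ell_n=c\,r\lambda_n$ is admissible for a constant $c>0$. Let $\sqrt r\le r'=o(r)$. Every sequence which is cheap with respect to $(\ell_n,r_n')$ is good. Indeed, if $\ell_n(\gamma_n)=O(r')$, then $\lambda_n(\gamma_n)\to0$. If $z$ is negligible, then $xzx^{-1}\to e$ uniformly for $x\in B(Ar)$ by \eqref{box}, and we apply (i) to $xz=(xzx^{-1})x$.

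We show by descending induction on $j$ that every sequence of size $o(r)$ in $H_j$ is good. This is trivial for $H_{s+1}=\{e\}$. Assume it for $H_{j+1}$. By Lemma \ref{layers} with $r'_n=\max(|z_n|,\sqrt{r_n})$, it suffices to treat a sequence $b\to e$ in $H_j$.

We claim that for $x\in G$ there is $b'=b_n'(x)\in G$, tending to $e$ uniformly in $x$, with
\begin{equation}\label{equi}
xbx^{-1}\in b'H_{j+1}.
\end{equation}
Since $G_1$ has finite index, we may suppose $x\in G_1$. If $j=0$, let $l=[\sk(x),\sk(b)]\in K'$. If $j\ge1$, let $l=\pi_j([x,b])=(\sk(x)-1)\pi_j(b)\in V_j'$. In both cases $l\in L$ tends to $e$ uniformly in $x$, and $l^{-1}[x,b]\in H_{j+1}$ by Lemma \ref{struct}. So \eqref{equi} holds with $b'=lb$.

Thus $xb=b'xz$ with $z=z_n(x)=x^{-1}b'^{-1}xb\in H_{j+1}$. Fix $A$. By \eqref{law}, $\sy_r(z)\to0$ uniformly for $x\in B(Ar)$. So we can choose $t=t_n\to\infty$ with $t=o(r)$ and $|z|=o(t)$ uniformly for these $x$.

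Let $m_H$ be a left Haar measure on $H=H_{j+1}$. A $t/2$-separated subset of $B(2t)$ has bounded cardinality, so $m_H(H\cap B(2t))\le Cm_H(H\cap B(t/2))$. Let $\sigma$ be the probability measure proportional to $(t-|h|)_+\,m_H(dh)$, and put $\bar F_n=\int\rho(h)F_n\,\sigma(dh)$. The induction hypothesis holds for every sequence, hence uniformly on $H\cap B(t)$. Therefore
\[
r^{-D/2}\|\bar F_n-F_n\|_2\to0 .
\]
The functions $\bar F_n$ satisfy (i), and $|\bar F_n(xz)-\bar F_n(x)|\le C|z|/t$ for all $x\in G$ and $z\in H\cap B(t)$. Consequently
\[
\bar F_n(xb)=\bar F_n(b'xz)=\bar F_n(x)+o(1)\qquad\text{uniformly for }x\in B(Ar).
\]
So $b$ is good, and the induction is complete.

Finally, by Lemma \ref{open} each of the finitely many cosets of $H_0=G_1$ in $G$ contains a bounded good sequence. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We may suppose $f\ge0$. In \eqref{pair} take $\psi'=f$ and let $\psi$ run through an approximate identity. Then $\varphi\to f$ uniformly, with supports in a fixed compact set. By Theorem \ref{t1} it therefore suffices to treat $\varphi$, and we may normalize $\int\psi\,dm=\int\psi'\,dm=1$. It also suffices to prove that, for any sequence $z_n\in G$, the difference in the theorem tends to zero along a subsequence of any given subsequence.

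Put $r=\sqrt n$, and take $x=z_n$ and $y=e$ in \eqref{fn} and \eqref{pair}. By \eqref{diss} and \eqref{L2} there is $i=i_n\in[n/3,2n/3]$ with $\cE_\kappa[f_i]\le Cr^{-D-2}$. Let
\[
F_n=r^Df_i,\qquad F_n'=r^Df_{n-i}',
\]
so that
\begin{equation}\label{In}
I_n:=n^{D/2}\int\varphi(z_n^{-1}g)\,\mu^n(dg)=r^{-D}\langle F_n,F_n'\rangle .
\end{equation}
By Theorem \ref{t1}, $F_n$ and $F_n'$ are uniformly bounded. By the same theorem and the uniform continuity of $\psi$, $F_n$ satisfies (i) of Lemma \ref{reg}. It satisfies (iii) by the choice of $i$. Furthermore, $r^{-D}F_n\,dm$ and $r^{-D}F_n'\,dm$ are the laws of
\[
uz_n^{-1}S_i\qquad\text{and}\qquad u'S_{n-i}^{-1},
\]
where $u,u'$ are independent of the walk and have densities $\psi,\psi'$. We may suppose that $i/n\to t$. Since $\sx(g^{-1})=-\sk(g)^{-1}\sx(g)$, Lemma \ref{clt} shows that the image of the second law under $\sy_r$ tends weakly to the law with density $q'(y)=p_{1-t}(-y)$. By \eqref{haar} and the bound on $F_n'$, this density is bounded. So all $p_t$ are bounded, and $p=p_{1/2}*p_{1/2}$ vanishes at infinity.

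Suppose first that $|z_n|/r\to\infty$. For each $A$, the mass of $B(Ar)$ under the first law tends to $0$, while the mass of its complement under the second law is small if $A$ is large. Hence $I_n\to0$. Also $p(\sy_r(z_n))\to0$.

Otherwise we may suppose that $\sy_r(z_n)\to\zeta$ and $\sk(z_n)\to k$. The image of the first law under $\sy_r$ then tends weakly to the law with density $q(y)=p_t(k^{-1}\zeta\circ y)$. In particular (ii) holds. Let $\eta_\ep$ be a continuous $K$-invariant probability density on $\fn$ supported in $\{\|y\|\le\ep\}$, and put
\[
F_n^\ep(g)=r^{-D}\int F_n(gh)\,\eta_\ep(\sy_r(h))\,m(dh)=r^{-D}\int F_n(h)\,\eta_\ep\big((-\sy_r(g))\circ_r\sy_r(h)\big)\,m(dh).
\]
By Lemma \ref{reg}, a diagonal argument and \eqref{haar},
\[
\lim_{\ep\to0}\limsup_{n\to\infty}r^{-D/2}\|F_n^\ep-F_n\|_2=0 .
\]
On the other hand, let $q^\ep(y)=\int q(y\circ w)\eta_\ep(w)\,dw$. Weak convergence gives $F_n^\ep(g)-q^\ep(\sy_r(g))\to0$ uniformly on $B(Ar)$, for each $A$. Since the $F_n^\ep$ are bounded uniformly in $n$, it follows that $r^{-D}\langle F_n^\ep,F_n'\rangle\to\int q^\ep q'\,dy$. Letting $\ep\to0$ in \eqref{In}, we obtain
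\[
\lim_{n\to\infty}I_n=\int p_t(k^{-1}\zeta\circ y)\,p_{1-t}(-y)\,dy=p(k^{-1}\zeta)=p(\zeta).
\]
As $\int\varphi\,dm=1$, the theorem is proved.
\end{proof}

\section{Proof of Theorem \ref{t3}: Jump-Diffusions}\label{s5}

\begin{proof}[Proof of Theorem \ref{t3}]
Fix $o\in X$. The group $G$ is locally compact and second countable, the stabilizer $G_o$ is compact, and $m$ is the image of a left Haar measure under $g\mapsto go$. By the \v Svarc--Milnor lemma, $G$ is compactly generated and this map is a quasi-isometry. So $G$ has polynomial growth and $V(r)\asymp r^D$.

For $f\in C_c(X)$ the map $g\mapsto f\circ g$ is continuous in the supremum norm. Since $T_t$ commutes with $G$, the functions $T_tf$ have versions which are equicontinuous, uniformly in $t$. Evaluating at $o$, we get $G_o$-bi-invariant probability measures $\mu_t$ on $G$ with
\[
T_tf(go)=\int f(gho)\,\mu_t(dh).
\]
They are symmetric and form a convolution semigroup. Equicontinuity and $L^2$-continuity at $t=0$ show that $(T_t)$ is a Feller semigroup.

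We check (A) for $\mu=\mu_1$. Since $\mu_1=\mu_{1/2}*\check\mu_{1/2}$, its support contains $e$. So we need only exclude that the support lies in a proper closed subgroup $H$, which would contain $G_o$. In that case, for a small open neighbourhood $O$ of $e$, both $OHo$ and its complement have positive measure. Multiplication by the indicator of $OHo$ commutes with $T_1$, and hence with every $T_t$ by the spectral theorem. This contradicts irreducibility. The first assertion now follows from Theorem \ref{t1} and the semigroup property.

Suppose that $j$ satisfies the moment condition. Let $\sigma$ be the minimum of $1$ and the exit time from the open unit ball about $X_0$, and let $R=\sup_{t\le\sigma}d(X_0,X_t)$. The L\'evy system formula \cite[Section 5.3]{FOT} gives
\[
\mathbf E_xR^2\le4+2\int_{d(o,y)>1}\big(1+d(o,y)\big)^2\,j(o,dy)<\infty
\]
for almost every $x$, and by homogeneity for every $x$. Restarting at $\sigma$ repeatedly, we obtain independent copies $(\sigma_i,R_i)$ of $(\sigma,R)$. As $\sigma>0$ almost surely, $\mathbf P(\sigma_1+\dots+\sigma_{i-1}\le2)$ decays exponentially in $i$. By Minkowski's inequality,
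\[
\Big\|\sup_{t\le2}d(X_0,X_t)\Big\|_{L^2}\le\|R\|_{L^2}\sum_{i\ge1}\mathbf P(\sigma_1+\dots+\sigma_{i-1}\le2)^{1/2}<\infty .
\]
Hence $\mu_1$ satisfies (M), and the family $(\mu_\tau)_{1\le\tau\le2}$ is tight. For $t=n+\tau$ with $1\le\tau\le2$,
\[
T_tf(go)=\iint f(ghh'o)\,\mu^n(dh')\,\mu_\tau(dh).
\]
Applying Theorem \ref{t2} to the inner integral, with $z=(gh)^{-1}$, gives the second assertion.
\end{proof}

\section{Examples}\label{s6}

\subsection{Sharpness of the Hypotheses}
Every group $G$ considered here carries measures with (A) and (M). So Theorem \ref{t2} shows that the exponent in Theorem \ref{t1} is optimal for every $G$. Condition (M-1) cannot be weakened, since on $\R$ an infinite variance implies $\mu^n([-1,1])=o(n^{-1/2})$, see \cite{Es}. The next example shows that the $W$-invariance of $f$ is needed.

\begin{example}
Let $G=(\Z/2\Z)^{\Z^3}\rtimes\Z^3$, where $W=(\Z/2\Z)^{\Z^3}$ is the compact group of all lamp configurations. Here $D=3$. At each step the walker moves to a random neighbour with probability $1/2$. Otherwise it pauses, and during a pause it flips the lamp at its position with probability $1/4$. This step law is symmetric and finitely supported, and satisfies (A).

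Let $f$ vanish unless the walker is at $0$, and let it be $1$ or $-1$ there according as the lamp at $0$ is off or on. Then $f\in C_c(G)$ and $\int f\,dm=0$. Let $A_n$ be the event that the walker is at $0$ at time $n$, so that $u_n=\mathbf P(A_n)\asymp(1+n)^{-3/2}$. Let $J_n$ be the number of pauses at $0$ up to time $n$. We have $\mathbf E[J_n\mid A_n]\le\sum_{i\le n}u_iu_{n-i}/u_n\le C$. By Jensen's inequality,
\[
\int f\,d\mu^n=u_n\,\mathbf E\big[2^{-J_n}\mid A_n\big]\ge2^{-C}u_n .
\]
So $n^{3/2}\mu^n$ does not converge to a multiple of $m$.
\end{example}

\subsection{A Group with Infinitely Many Components}
\begin{example}
Let $\omega\in\C$ have modulus one and not be a root of unity. Let $G=\C^2\rtimes\Z$, where $1\in\Z$ acts by $(v,w)\mapsto\omega\,(v,v+w)$. This group is neither virtually nilpotent nor a group of Euclidean motions. Here $W$ is trivial, $N=\C^2\rtimes\R$ with $t$ acting by $(v,w)\mapsto(v,tv+w)$, and $K$ is the circle acting on $\C^2$ by scalars. Thus $\dim V_1=3$, $\dim V_2=2$ and $D=7$.

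Let $\Sigma\ni e$ be a finite symmetric set generating a dense subgroup, and let $U$ be a relatively compact Borel set with $m(U)>0=m(\partial U)$. By Theorem \ref{t2}, the proportion of words of length $n$ in $\Sigma$ whose value lies in $U$ is asymptotic to $p(0)\,m(U)\,n^{-7/2}$. No arithmetic condition on $\omega$ or $\Sigma$ is required.
\end{example}

\subsection{A Jump-Diffusion without a Heat Kernel}
\begin{example}
Let $X=G$ be the Heisenberg group, with left-invariant vector fields $Y_1$, $Y_2$ and $[Y_1,Y_2]$, the Carnot--Carath\'eodory distance, and Lebesgue measure $m$ in the corresponding exponential coordinates. Consider the symmetric L\'evy process with generator
\[
Au(x)=\frac12Y_1^2u(x)+\frac16\sum_{a\in\{\pm1,\pm\sqrt2\}}\big(u(x\exp aY_2)-u(x)\big).
\]
It diffuses in one direction and jumps in another. Started at $e$, its second coordinate stays in $\Z+\sqrt2\,\Z$, so all its transition probabilities are singular. It is irreducible, because $\exp\R Y_1$, $\exp Y_2$ and $\exp\sqrt2Y_2$ generate a dense subgroup. Here $D=4$ and $\cL=\frac12(Y_1^2+Y_2^2)$, and L\'evy's area formula gives $p(0)=1/4$. Therefore
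\[
\lim_{t\to\infty}t^2\,T_tf(x)=\frac14\int f\,dm\qquad\text{for all }f\in C_c(X)\text{ and }x\in X .
\]
\end{example}

\end{document}
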